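\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\ind}{{\bf 1}}
\newcommand{\bz}{{\bf z}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\arsinh}{arsinh}
\DeclareMathOperator{\TV}{TV}
\newtheorem{Thm}{Theorem}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}

\title{The monomer-dimer model near close packing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the critical behavior of the monomer-dimer model on the square lattice as the monomer activity $z$ tends to zero. The monomer density is asymptotic to a constant times $z^{8/7}$, which confirms the exponent estimated by Gaunt in 1969. On the scale $z^{-4/7}$ the monomers converge to a two-component Coulomb gas in the whole plane, and this scale is their screening length.
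\end{abstract}

\section{Introduction}

The monomer-dimer model is a random matching of a lattice in which each unmatched site, or monomer, has weight $z$. It goes back to Fowler and Rushbrooke \cite{FR}. On the square lattice the close-packed case $z=0$ was solved in 1961 (\cite{Kas,TF}). For $z>0$ no exact solution is known, but Heilmann and Lieb \cite{HL} proved that the free energy is analytic. The only critical point is thus $z=0$, and the problem is to describe the singularity there. From series expansions, Gaunt \cite{Gaunt} estimated that the dimer activity $z^{-2}$ diverges like $\rho^{-7/4}$ as the monomer density $\rho$ vanishes (see also \cite{Bax,Kong}).

In the free field description of close-packed dimers, monomers are magnetic charges. Fisher and Stephenson \cite{FS} predicted that their pair correlator decays like $r^{-1/2}$. Dub\'edat \cite{Dub15} proved that any fixed number of distant monomers interact like Coulomb charges, and his bosonization identities \cite{Dub11} express monomer correlators through the order and disorder variables of two critical Ising models. These results concern finitely many insertions. At any $z>0$ the monomers have a positive density, their interaction has long range, and the coefficients of the expansion in $z$ grow faster than the volume.

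In this article we sum that expansion. We prove that, as $z\searrow0$,
$$\rho(z)\sim\rho_*\,z^{8/7},\qquad f(z)-f(0)\sim\tfrac78\,\rho_*\,z^{8/7},$$
where $f$ is the free energy per site and $0<\rho_*<\infty$. This is Gaunt's law. The monomers of the infinite-volume measure, rescaled by $z^{4/7}$ and marked with their color, converge to a rotation invariant point process of intensity $\rho_*$. It is the thermodynamic limit of the neutral Coulomb gas with pair weights $|x-y|^{\pm1/2}$. The mean range of the monomer covariance is of order $z^{-4/7}$. The precise statement is Theorem \ref{Thm:main}. To our knowledge the exponent of $\rho$ was previously known only to lie between $1$ and $2$.

The main step is a screening estimate which is uniform in $z$. Monomer covariances are connection probabilities for the paths formed by two independent matchings. Long paths would give a large response to an external electric field, and we bound this response by a trace inequality which separates the field from the monomers.

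The article has three further sections. Sect.~2 collects the properties of monomer correlators and proves the screening estimate. The asymptotics are derived in Sect.~3. Related work, two questions left open, and consequences for matchings are discussed in Sect.~4.

\section{Monomers and screening}

\subsection{The model}

A site $v=(v_1,v_2)\in\Z^2$ is black, with charge $q(v)=1$, if $v_1+v_2$ is even. Otherwise it is white, with charge $q(v)=-1$. Given activities $\bz=(z_v)$, $z_v\geq0$, a matching has weight $\prod_vz_v^{n_v}$, where $n_v$ is the indicator that $v$ is a monomer. Let $Z_N(\bz)$ be the partition function on the torus $\T_N=(\Z/N\Z)^2$, with $N$ even. We write $Z_N(z)$ when the activity is constant. The following facts are classical.
\begin{itemize}
\item (\cite{Kas}) $N^{-2}\log Z_N(0)$ converges to $f(0)=\frac1{4\pi}\int_0^{2\pi}|\arsinh\cos k|\,dk$.
\item (\cite{HL}) $Z_N(z)=\prod_{i=1}^{N^2/2}(z^2+\lambda_i^2)$ with real $\lambda_i$. The limit $f(z)=\lim N^{-2}\log Z_N(z)$ exists and is analytic for $z>0$.
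\item (\cite{HL,vdB}) For $z>0$ there is a unique Gibbs measure $\mu_z$ on matchings of $\Z^2$. Its monomer density is $\rho(z)=\mu_z(n_0)=zf'(z)$.
\end{itemize}
Set
$$F_N(z)=N^{-2}\log\frac{Z_N(z)}{Z_N(0)},\qquad F(z)=\lim_NF_N(z)=f(z)-f(0).$$
Since $F_N(z)=N^{-2}\sum_i\log(1+z^2/\lambda_i^2)$, we have
\begin{equation}\label{eq:doubling}
F_N(tz)\leq t^2F_N(z)\qquad(t\geq1).
\end{equation}
Throughout, $z$ is smaller than a small absolute constant, and $c,C$ are positive absolute constants which may change from line to line.

\subsection{Superpositions}

Take two independent matchings of $\T_N$ with the same activities $\bz$, and let $n,n'$ be their monomer indicators. Their symmetric difference consists of cycles and paths, and the endpoints of the paths are the sites where $n_v\neq n'_v$. Write $u\leftrightarrow v$ if $u,v$ are the two endpoints of a path. Exchanging the matchings along a path preserves the product of their weights. Moreover, by the parity of the length of the path,
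$$q(u)(n_u-n'_u)=-q(v)(n_v-n'_v)\qquad\text{if }u\leftrightarrow v.$$
Given the unordered superposition, the paths therefore carry independent uniform signs. For $u\neq v$ this gives
$$\kappa(u,v):=\Cov(n_u,n_v)=\tfrac12\E\big((n_u-n'_u)(n_v-n'_v)\big)=-\tfrac12q(u)q(v)\,\P(u\leftrightarrow v).$$
Summing over $v$, we get $\sum_{v\neq u}|\kappa(u,v)|=\frac12\P(n_u\neq n'_u)=\Var(n_u)$.

Call a function $\Phi$ of $(n_u)_{u\in S}$ {\em admissible} if it changes by at most $1$ when a single $n_u$ is changed. Let $v\notin S$, and write $\Cov(\Phi,n_v)=\frac12\E((\Phi-\Phi')(n_v-n'_v))$. Exchanging the matchings along the path from $v$ reverses the sign of $n_v-n'_v$. It changes $\Phi-\Phi'$ by at most $2$, and only if the path ends in $S$. Hence $|\Cov(\Phi,n_v)|\leq\frac12\sum_{u\in S}\P(u\leftrightarrow v)$.

Finally, for a real function $g$ let $Q(g)=\sum_vg(v)q(v)n_v$. Averaging over the signs of the paths,
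$$\E(e^{Q(g)})\,\E(e^{-Q(g)})=\E\Big(\prod_{\{u,v\}:\,u\leftrightarrow v}\cosh(g(u)-g(v))\Big),$$
and we apply Jensen's inequality to the right-hand side. Altogether:

\begin{Lem}\label{Lem:paths}
For any activities on $\T_N$:
\begin{enumerate}
\item $q(u)q(v)\kappa(u,v)\leq0$ for $u\neq v$, and $\sum_{v\neq u}|\kappa(u,v)|=\Var(n_u)\leq\E(n_u)$.
\item If $\Phi$ is admissible on $S$ and $v\notin S$, then $|\Cov(\Phi,n_v)|\leq\sum_{u\in S}|\kappa(u,v)|$.
\item $\sum_{u,v}|\kappa(u,v)|\log\cosh(g(u)-g(v))\leq\log\E(e^{Q(g)})+\log\E(e^{-Q(g)})$.
\end{enumerate}
\end{Lem}

Take a constant activity $z$ and neighboring sites $b,w$. By the first item,
$$\E(n_b)^2\leq\E(n_bn_w)=z^2\,\P(b\text{ is matched to }w)\leq z^2/4.$$
Thus $zF_N'(z)=\E(n_b)\leq z/2$, and in the limit
\begin{equation}\label{eq:linear}
F(z)=\int_0^z\rho(t)\,\frac{dt}t\leq\frac z2.
\end{equation}

\subsection{Monomer correlators}

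For a finite set of sites $A$, let $M_N(A)$ be the number of perfect matchings of $\T_N\setminus A$ divided by $Z_N(0)$. It vanishes unless $A$ is neutral, that is, has total charge zero.

{\bf From the torus to the plane.}

The monomer correlator $M(A)$ of \cite{Dub11,Dub15} is the limit of the same ratio along planar graphs exhausting $\Z^2$. The mappings of \cite[Sects.~2.1, 2.5]{Dub11} show that $M_N(A)\to M(A)$, as follows.

Dimers on $\Z^2$ are equivalent to a 6-vertex model whose edges are the dimer sites. A monomer replaces the identity matrix joining the two halves of an edge by a fixed rank one matrix. Abelian duality is a change of basis on each edge. It turns the vertex weights into the 8-vertex weights $(w,w,1,-w^2)$, $w=\sqrt2-1$, and each monomer into another fixed $2\times2$ matrix. Expanding these matrices gives 8-vertex configurations with defects on an even subset of $A$. Reversing the arrows along fixed paths which pair the defects removes them. Since no vertex weight vanishes, this multiplies the weight by a function of the arrows in a fixed window. In the absence of defects the sign of the last weight is immaterial, and the arrows are the products $\sigma\sigma^\dagger$ of adjacent spins of two critical Ising models.

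The ratio of partition functions is therefore the expectation of a local function of $(\sigma,\sigma^\dagger)$ which does not depend on the ambient graph. On the torus this expectation is a mixture over the four periodicity types. The critical Ising model has a unique Gibbs measure, so the limit along tori equals the limit along the planar boxes of \cite[Sect.~3.2]{Dub11}.

{\bf Coulomb asymptotics.}

For $x,y\in(\R^2)^n$ with distinct coordinates, set
$$W_n(x,y)=\frac{\prod_{i<j}|x_i-x_j|^{1/2}|y_i-y_j|^{1/2}}{\prod_{i,j}|x_i-y_j|^{1/2}}.$$
We use the following theorem of Dub\'edat (\cite{Dub15}; see \cite[Sect.~2.5]{Dub11} for the case of $\Z^2$). {\em For each $n$ there is $c_n>0$ such that, if the sites $b_i$ are black, the sites $w_i$ are white, and $\delta b_i\to x_i$, $\delta w_i\to y_i$ as $\delta\searrow0$, then}
\begin{equation}\label{eq:coulomb}
\delta^{-n/2}M(\{b_1,\dots,b_n,w_1,\dots,w_n\})\longrightarrow c_nW_n(x,y).
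\end{equation}
In particular $M(b,w)\sim c_1|b-w|^{-1/2}$ at large distance, and $M(b,w)\leq C|b-w|^{-1/2}$ for all $b,w$.

{\bf Switching.}

Superpose perfect matchings of $\T_N\setminus A$ and $\T_N\setminus A'$, and exchange them along the path starting from a given $u\in A\triangle A'$. This operation is injective, so that in the limit
\begin{equation}\label{eq:switch}
M(A)M(A')\leq\sum_{v\in(A\triangle A')\setminus\{u\}}M(A\triangle\{u,v\})\,M(A'\triangle\{u,v\}).
\end{equation}
For $A'=\varnothing$ this reads $M(A)\leq\sum_{v\in A\setminus\{u\}}M(u,v)M(A\setminus\{u,v\})$. By induction,
\begin{equation}\label{eq:perm}
M(\{b_1,\dots,b_n,w_1,\dots,w_n\})\leq\sum_{\pi\in\mathfrak S_n}\prod_iM(b_i,w_{\pi(i)}).
\end{equation}

Next let $A$ be neutral and $b,w\notin A$. Apply \eqref{eq:switch} with $u=b$ to the pairs $(A\cup\{b,w\},\varnothing)$ and $(A,\{b,w\})$. This gives
$$\big|M(A\cup\{b,w\})-M(A)M(b,w)\big|\leq\sum_{w'\in A}M(b,w')M(A\triangle\{w,w'\})+\sum_{b'\in A}M(b',w)M(A\triangle\{b,b'\}),$$
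where $w'$ is white and $b'$ is black. Pass to the limit \eqref{eq:coulomb} in this inequality, and then translate the positions of $b,w$ together to a large distance $D$. The right-hand side is $O(D^{-1})$, while $W_{n+1}\to W_nW_1$. Hence $c_{n+1}=c_nc_1$, and
\begin{equation}\label{eq:cn}
c_n=c_1^n.
\end{equation}

{\bf Activities with finite support.}

If $\bz$ has finite support, set
$$\Xi(\bz)=\sum_AM(A)\prod_{v\in A}z_v=\lim_N\frac{Z_N(\bz)}{Z_N(0)}\geq1.$$
The law of the monomer set on $\T_N$ converges to the law $\P_\bz$ which gives $A$ a probability proportional to its term in this sum. Lemma \ref{Lem:paths} passes to the limit. By \eqref{eq:switch} with $A'=\varnothing$, we have $\E_\bz(n_u)\leq z_u\sum_vz_vM(u,v)$. Consequently:

\begin{Lem}\label{Lem:crude}
If $\bz\leq z$ is supported in a square of side $L$, then $\E_\bz(n_u)\leq Cz_u\,z\,L^{3/2}$ for all $u$.
\end{Lem}

\subsection{Transfer matrices}

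We use the row transfer matrix of Lieb \cite{Lieb}. For subsets $s,s'$ of a row of $\T_N$, let $T(s,s')=0$ if they intersect. Otherwise let $T(s,s')$ be the number of perfect matchings of the row with $s\cup s'$ removed. Here $s,s'$ record the sites matched downward and upward. The matrix $T$ is symmetric, and it remains so if monomers with any activities are allowed in the row.

Let $\|\cdot\|$ be the Schatten norm of index $N$, so that $\|P\|^N=\tr(PP^t)^{N/2}$ and $\|T\|^N=Z_N(0)$. H\"older's inequality states that $|\tr(P_1\cdots P_N)|\leq\prod_i\|P_i\|$.

{\bf Constant activity in a rectangle.}

Let $I,J$ be intervals. H\"older's inequality for the column matrices gives
\begin{equation}\label{eq:band}
Z_N(z\ind_{I\times\Z/N\Z})\leq Z_N(0)\,e^{N|I|F_N(z)}.
\end{equation}
Applying it once more to the row matrices and letting $N\to\infty$, we obtain the chessboard estimate
\begin{equation}\label{eq:chess}
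\log\Xi(z\ind_{I\times J})\leq|I||J|\,F(z).
\end{equation}
For a square of side $L=\lceil z^{-4/7}\rceil$, the terms with at most two monomers give $\Xi\geq1+cz^2L^{7/2}\geq1+c$. Hence $F(z)\geq cz^{8/7}$. We define a length $\xi$ from the free energy; with \eqref{eq:linear}, it satisfies
\begin{equation}\label{eq:xi}
\xi=F(z)^{-1/2},\qquad(2/z)^{1/2}\leq\xi\leq Cz^{-4/7}.
\end{equation}

{\bf An external field.}

Let $B$ be a square of side $L\geq\xi$, and let $g_0(v)=\pm v_1/\xi$ or $\pm v_2/\xi$. We want to bound $\Xi(ze^{qg_0}\ind_B)$. By neutrality we may replace $g_0$ by any function which differs from it by a constant on $B$. We take
$$g(v)=\frac L\xi\,\chi\Big(\frac{v-v_B}L\Big),$$
where $v_B$ is the center of $B$, and $\chi$ is a fixed smooth function with compact support which equals the relevant signed coordinate on $[-1,1]^2$. The first differences of $g$ are $O(1/\xi)$ and its second differences are $O(1/(\xi L))$.

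Every site is a monomer or belongs to one dimer, so for any matching of $\T_N$,
$$Q(g)=\sum_vq(v)g(v)+J_1+J_2,\qquad J_i=\sum_{v\text{ matched to }v+e_i}q(v)\big(g(v+e_i)-g(v)\big).$$
The first sum is $O(L/\xi)$, as one sees by grouping the sites in $2\times2$ blocks. By the Cauchy-Schwarz inequality and symmetry, it is enough to bound the sum $\Sigma$ of $e^{2J_2}$ times the weight, over matchings with activities $z\ind_B$.

Set $a_{j,y}=2(g(j,y+1)-g(j,y))$. Identify the space indexed by subsets of a row with $(\R^2)^{\otimes N}$, and define
$$X_y=\bigotimes_{j:\,(j,y)\in B}\begin{pmatrix}\cosh z&\sinh z\\ \sinh z&\cosh z\end{pmatrix},\qquad Y_y(s,s)=\exp\Big(\sum_{j\in s}a_{j,y}\,q(j,y)\Big),$$
where $Y_y$ is diagonal and $X_y$ acts as the identity on the remaining factors. A monomer can be recorded as a vertical edge above it of which only the lower half is occupied. This inserts the matrix $\left(\begin{smallmatrix}1&0\\z&1\end{smallmatrix}\right)$ on the edge, and this matrix is entrywise at most the corresponding factor of $X_y$. Therefore
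$$\Sigma\leq\tr\prod_y(TX_yY_y)\leq\prod_y\|Y_{y-1}TX_y\|.$$
For symmetric matrices $X,Y$, H\"older's inequality gives
$$\|YTX\|^N=\tr(Y^2T\,X^2T)^{N/2}\leq\|Y^2T\|^{N/2}\|X^2T\|^{N/2}.$$
Thus the field and the monomers are separated:
\begin{equation}\label{eq:separate}
\log\frac\Sigma{Z_N(0)}\leq\frac12\sum_y\left(\log\frac{\|X_y^2T\|}{\|T\|}+\log\frac{\|Y_y^2T\|}{\|T\|}\right).
\end{equation}
Only $O(L)$ rows contribute to this sum.

{\bf The monomer factor.}

Let $y$ be a row meeting $B=I\times J$. In $\|X_y^2T\|^N=\tr(X_y^4T^2)^{N/2}$, every other layer of vertical edges carries the matrix $X_y^4$. Apart from a factor $\cosh4z$ for each such edge in the columns $I$, the weight is $\tanh4z\leq4z$ for each half-occupied edge. Each site touches exactly one of these layers, so the configurations inject into matchings with monomers in the columns $I$. By \eqref{eq:band} and \eqref{eq:doubling},
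\begin{equation}\label{eq:X}
\log\frac{\|X_y^2T\|}{\|T\|}\leq L\big(4z^2+16F_N(z)\big).
\end{equation}

{\bf The field factor.}

Fix a row $y_0$. Write $a_j=a_{j,y_0}$ and $\TV(a)=\sum_j|a_{j+1}-a_j|$. For a perfect matching, let $H_y$ be the sum of $a_jq(j,y)$ over those $j$ for which $(j,y)$ is matched upward. Then $\|Y_{y_0}^2T\|^N$ is the sum over perfect matchings of $\exp(4\sum_{y\equiv y_0\,(2)}H_y)$.

The difference $H_y-H_{y-1}$ is the sum of $a_jq(j,y)$ over the sites of row $y$ which are matched vertically. The sum over the whole row, and the sum over the sites matched horizontally, are both at most $\TV(a)$ in absolute value, since their terms come in adjacent pairs of opposite charge. So $|H_y-H_{y-1}|\leq2\TV(a)$, and
\begin{equation}\label{eq:Zb}
\|Y_{y_0}^2T\|^N\leq e^{2N\TV(a)}Z^\beta,\qquad Z^\beta=\sum_{\text{perfect matchings}}\exp\Big(2\sum_yH_y\Big).
\end{equation}
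Here $Z^\beta$ is a dimer partition function in which a vertical edge of column $j$ has weight $e^{\pm\beta_j}$, with $\beta_j=2a_j$. Since $z$ is small, $|\beta_j|\leq\frac12$.

By Kasteleyn's formula on the torus \cite{Kas}, $Z^\beta$ is at most twice the largest of four absolute determinants, one for each choice of periodic or antiperiodic boundary conditions. These are the determinants of the block from white to black sites of the operator
$$({\sf K}\psi)(j,y)=\psi(j+1,y)+\psi(j-1,y)+ie^{\beta_j}\psi(j,y+1)+ie^{-\beta_j}\psi(j,y-1).$$
The vertical shift commutes with ${\sf K}$ and exchanges the colors, so this block has absolute determinant $|\det{\sf K}|^{1/2}$. Fourier transform in $y$ splits ${\sf K}$ into $N$ cyclic tridiagonal matrices ${\sf K}_k$, with diagonal entries $2i\cos(k-i\beta_j)$. The frequencies $k$ are equally spaced on the circle. By the transfer matrix formula for such determinants,
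$$|\det{\sf K}_k|\leq2+\Big|\tr\prod_j{\sf A}(k-i\beta_j)\Big|,\qquad{\sf A}(\theta)=\begin{pmatrix}2\cos\theta&1\\1&0\end{pmatrix},$$
with equality for $\beta=0$ and one of the two horizontal boundary conditions.

The function $\varphi(\theta)=\arsinh\cos\theta$ is analytic in a neighborhood of the strip $|\Im\theta|\leq\frac12$. There ${\sf A}=PDP^{-1}$, where
$$D=\begin{pmatrix}e^\varphi&0\\0&-e^{-\varphi}\end{pmatrix},\qquad P=\begin{pmatrix}e^\varphi&-e^{-\varphi}\\1&1\end{pmatrix},\qquad\det P=2\cosh\varphi\neq0.$$
With an index $j$ for evaluation at $k-i\beta_j$, the trace above is $\tr\prod_jD_jP_j^{-1}P_{j+1}$. The operator norm of $P_j^{-1}P_{j+1}$ is at most $e^{C|\beta_{j+1}-\beta_j|}$. Since $\varphi$ is real on $\R$, we have $\Re\varphi(k-i\beta_j)=\varphi(k)+O(\beta_j^2)$, so the operator norm of $D_j$ is at most $e^{|\varphi(k)|+C\beta_j^2}$. Outside of $n$ consecutive columns, with $n$ independent of $N$, all the factors equal $D(k)$. It follows that
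$$|\det{\sf K}_k|\leq e^{N|\varphi(k)|+{\cal E}}\big(1+3e^{-(N-n)|\varphi(k)|}\big),\qquad{\cal E}=C\Big(\sum_ja_j^2+\TV(a)\Big).$$

The function $|\varphi|$ is continuous and piecewise smooth, so $\sum_k|\varphi(k)|=2Nf(0)+O(1/N)$. The zeros of $\varphi$ are simple, so the product over $k$ of the last factor stays bounded as $N\to\infty$. Hence $\log Z^\beta\leq N^2f(0)+N{\cal E}+O(1)$. For $\beta=0$, the case of equality gives $|\det{\sf K}_k|\geq e^{N|\varphi(k)|}$, and so $\log Z_N(0)\geq N^2f(0)-O(1)$. With \eqref{eq:Zb}, we conclude that
\begin{equation}\label{eq:Y}
\limsup_{N\to\infty}\log\frac{\|Y_{y_0}^2T\|}{\|T\|}\leq C\Big(\sum_ja_j^2+\TV(a)\Big)\leq C\Big(\frac L{\xi^2}+\frac1\xi\Big).
\end{equation}

Insert \eqref{eq:X} and \eqref{eq:Y} into \eqref{eq:separate}, and use $z^2\leq C\xi^{-2}$ and $L\geq\xi$. Since $\Xi$ increases with the activities, we have proved:

\begin{Lem}\label{Lem:field}
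If $\bz\leq z$ is supported in a square of side $L\geq\xi$, and $g_0(v)=\pm v_i/\xi$, then $\log\Xi(\bz e^{qg_0})\leq CL^2/\xi^2$.
\end{Lem}

\subsection{Screening}

Let $\bz$ be as in Lemma \ref{Lem:field}. By Jensen's inequality, \eqref{eq:chess} and \eqref{eq:doubling},
$$(\log2)\sum_u\E_\bz(n_u)\leq\log\frac{\Xi(2\bz)}{\Xi(\bz)}\leq L^2F(2z)\leq\frac{4L^2}{\xi^2}.$$
By Lemma \ref{Lem:paths}(1), it follows that $\sum_{u,v}|\kappa(u,v)|\leq CL^2/\xi^2$. Furthermore, $\E_\bz(e^{Q(g_0)})\leq\Xi(\bz e^{qg_0})$, so Lemmas \ref{Lem:paths}(3) and \ref{Lem:field} give
$$\sum_{u,v}|\kappa(u,v)|\log\cosh\frac{u_i-v_i}\xi\leq\frac{CL^2}{\xi^2}\qquad(i=1,2).$$
As $\log\cosh t\geq|t|-1$, we obtain the estimate on which the rest of the article is based. It holds for arbitrary inhomogeneous activities below $z$.

\begin{Lem}[Screening]\label{Lem:screen}
If $\bz\leq z$ is supported in a square of side $L\geq\xi$, then under $\P_\bz$,
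$$\sum_{u,v}|u-v|\,|\kappa(u,v)|\leq CL^2/\xi.$$
\end{Lem}

\section{Asymptotic analysis}

\subsection{Removing the volume cutoff}

For a finite set $U$, write $\E_U$ for the expectation under $\P_{z\ind_U}$. Let $\Phi$ be admissible on a finite set $S$, and let $\Phi_x$ be its translate by a black site $x$.

Suppose that $U\subset U'$ lie in a square of side $L\geq\xi$. Let $V$ be a set of black sites such that $V+S$ is at distance at least $r$ from the complement of $U$, where $1\leq r\leq L$. For $t\in[0,1]$, let $\E_t$ and $\kappa_t$ refer to activity $z$ on $U$ and $tz$ on $U'\setminus U$. Then $t\frac d{dt}\E_t(\Phi_x)=\sum_{v\in U'\setminus U}\Cov_t(\Phi_x,n_v)$. By Lemma \ref{Lem:paths}(2),
$$\sum_{x\in V}\Big|t\frac d{dt}\E_t(\Phi_x)\Big|\leq|S|\sum_{u\in V+S}\ \sum_{v\in U'\setminus U}|\kappa_t(u,v)|.$$
We bound the double sum in two ways. By Lemma \ref{Lem:screen} it is at most $CL^2/(\xi r)$. By Lemmas \ref{Lem:paths}(1) and \ref{Lem:crude}, and by \eqref{eq:xi}, it is at most
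$$\sum_{v\in U'\setminus U}\E_t(n_v)\leq Ctz^2L^{7/2}\leq Ct(L/\xi)^{7/2}.$$
Integrating the smaller bound against $dt/t$ yields
\begin{equation}\label{eq:interp}
\sum_{x\in V}|\E_{U'}(\Phi_x)-\E_U(\Phi_x)|\leq C|S|\,\frac{L^2}{\xi r}\log\frac{eL}\xi.
\end{equation}

Let $\Lambda_\ell=\{-\ell+1,\dots,\ell\}^2$. For even $\ell\geq\xi$ with $S\subset\Lambda_{\ell/2}$, define $m_\ell(\Phi)$ as the average of $\E_{\Lambda_{2\ell}}(\Phi_x)$ over black $x\in\Lambda_\ell$. The square $\Lambda_{2\ell}$ is the disjoint union of the four translates $o+\Lambda_\ell$, $o\in\{\pm\ell\}^2$. For each of them apply \eqref{eq:interp} with $U=o+\Lambda_{2\ell}$, $U'=\Lambda_{4\ell}$, $r=\ell/2$, and $V$ the set of black sites of $o+\Lambda_\ell$. By translation invariance of $M$,
$$|m_{2\ell}(\Phi)-m_\ell(\Phi)|\leq C|S|\,\frac{\log(e\ell/\xi)}{\xi\ell}.$$

Now fix $z$ and let $\ell\to\infty$. On the torus, the measure with activities $z\ind_{\Lambda_{2\ell}}$ satisfies the Gibbs property for activity $z$ inside $\Lambda_{2\ell}$. By uniqueness of the Gibbs measure, $\E_{\Lambda_{2\ell}}(\Phi_x)\to\mu_z(\Phi)$, uniformly in black $x\in\Lambda_\ell$. Summing the previous bound over the scales $2^k\ell$, we get:

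\begin{Lem}\label{Lem:cutoff}
If $\ell\geq\xi$ is even and $\Phi$ is admissible on $S\subset\Lambda_{\ell/2}$, then
$$|\mu_z(\Phi)-m_\ell(\Phi)|\leq C|S|\,\frac{\log(e\ell/\xi)}{\xi\ell}.$$
\end{Lem}

\subsection{The exponent}

So far $\xi$ is only known to satisfy \eqref{eq:xi}. Apply Lemma \ref{Lem:cutoff} to $\Phi=n_0$, with $\ell$ an even integer in $[K_0\xi,K_0\xi+2]$. Choose the absolute constant $K_0$ so large that the error is at most $\xi^{-2}/4=F(z)/4$. By Lemma \ref{Lem:crude}, $m_\ell(n_0)\leq Cz^2\xi^{3/2}$. Hence
$$zF'(z)=\rho(z)\leq\left(\frac14+C\Big(\frac{z^{8/7}}{F(z)}\Big)^{7/4}\right)F(z).$$
There is thus $C_1$ such that $zF'(z)\leq F(z)/2$ whenever $F(z)\geq C_1z^{8/7}$.

Suppose that $F(z_1)>C_1z_1^{8/7}$ for some small $z_1$. As $z$ decreases from $z_1$, and as long as $F(z)\geq C_1z^{8/7}$, we have $F(z)\geq F(z_1)(z/z_1)^{1/2}$. The latter bound implies $F(z)>C_1z^{8/7}$, so by continuity it holds for all $z\leq z_1$. This contradicts \eqref{eq:linear}. Consequently
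\begin{equation}\label{eq:order}
cz^{8/7}\leq F(z)\leq Cz^{8/7},\qquad cz^{-4/7}\leq\xi\leq Cz^{-4/7}.
\end{equation}

\subsection{The Coulomb gas}

From now on $\delta=z^{4/7}$. We identify a monomer configuration with the marked point configuration $\{(\delta v,q(v)):n_v=1\}$.

{\bf Bounded regions.}

Let ${\cal U}\subset\R^2$ be a square, not necessarily parallel to the axes. The {\em Coulomb gas} in ${\cal U}$ consists of $n\geq0$ positive charges $x_i$ and $n$ negative charges $y_i$ in ${\cal U}$, with law proportional to
\begin{equation}\label{eq:gas}
\frac{(c_1/4)^n}{(n!)^2}\,W_n(x,y)\,dx\,dy.
\end{equation}
Let $U$ be the set of sites $v$ with $\delta v\in{\cal U}$, up to $O(1)$ boundary layers. After rescaling, each color has density $\delta^{-2}/2$, and $z^2\delta^{-7/2}=1$. By \eqref{eq:coulomb} and \eqref{eq:cn}, the terms of $\Xi(z\ind_U)$ with $2n$ monomers form a Riemann sum for \eqref{eq:gas}. By \eqref{eq:perm}, the corresponding step function is dominated by the integrable function
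$$\frac{C^n}{(n!)^2}\sum_{\pi\in\mathfrak S_n}\prod_i|x_i-y_{\pi(i)}|^{-1/2}$$
on a fixed neighborhood of ${\cal U}^{2n}$. Its integral is at most $C({\cal U})^n/n!$. By dominated convergence, \eqref{eq:gas} has finite mass and $\P_{z\ind_U}$ converges to the Coulomb gas in ${\cal U}$. The number of points is uniformly integrable.

{\bf The whole plane.}

Let $\nu_K$ be the law of the Coulomb gas in $[-2K,2K]^2$, seen from an independent uniform point of $[-K,K]^2$. Fix $R\geq1$. Let $\Phi$ be a continuous function of the finite marked configuration in the window $[-R,R]^2$, which changes by at most $1$ when a point is added. On the lattice it is admissible, with $|S|\leq CR^2\delta^{-2}$.

For $\ell$ even with $\delta\ell\to K$, the previous paragraph shows that $m_\ell(\Phi)\to\nu_K(\Phi)$; the limit has no point on the boundary of the window. By Lemma \ref{Lem:cutoff} and \eqref{eq:order}, for $K\geq CR$,
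\begin{equation}\label{eq:cauchy}
\limsup_{z\searrow0}|\mu_z(\Phi)-\nu_K(\Phi)|\leq CR^2\,\frac{\log K}K.
\end{equation}
Comparing two values of $K$, we get
\begin{equation}\label{eq:cauchy2}
|\nu_K(\Phi)-\nu_{K'}(\Phi)|\leq CR^2\,\frac{\log K}K\qquad(K'\geq K\geq CR).
\end{equation}
This applies to every continuous $\Phi$ with values in $[0,1]$. The restrictions of the $\nu_K$ to any window are therefore Cauchy in total variation, and they converge to those of a point process $\nu$. By \eqref{eq:cauchy}, $\mu_z$ converges in law to $\nu$.

Like each $\nu_K$, the process $\nu$ has no coincident points, and it is invariant under charge conjugation and under reflection in the axes. It is stationary, since a fixed translation changes $\nu_K$ by $O(1/K)$ in total variation.

Let ${\cal N}$ be the number of points in the window. Applying \eqref{eq:cauchy2} to $({\cal N}-p)_+$ for large $p$ shows that ${\cal N}$ is uniformly integrable under $\nu_K$ as $K\to\infty$. So $\nu$ has a finite intensity $\rho_*$, and $\nu_K({\cal N})\to4R^2\rho_*$. Now \eqref{eq:cauchy} with $\Phi={\cal N}$ gives
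$$\delta^{-2}\rho(z)\longrightarrow\rho_*.$$
By \eqref{eq:linear}, $z^{-8/7}F(z)\to\frac78\rho_*$, and by \eqref{eq:order}, $\rho_*>0$.

{\bf Rotations.}

Let $O$ be a rotation, $K$ large, and $\Phi$ as above with values in $[0,1]$. Let $U$ be the set of sites in $\delta^{-1}O[-2K,2K]^2$, and $V$ the set of black sites in $\delta^{-1}O[-K,K]^2$. Take $\ell$ even with $\delta\ell\to K^{4/3}$. For each black $o\in\Lambda_\ell$, apply \eqref{eq:interp} to $o+U\subset\Lambda_{2\ell}$ and $o+V$, with $r$ of order $K/\delta$. This gives
$$\Big|\frac1{|V|}\sum_{x\in V}\E_U(\Phi_x)-\frac1{|V|}\sum_{x\in V}\E_{\Lambda_{2\ell}}(\Phi_{o+x})\Big|\leq CR^2K^{-1/3}\log K.$$
The average over $o$ of the second term is $m_\ell(\Phi)+O(K^{-1/3})$. As $z\searrow0$, the first term converges to $(O\nu_K)(\Phi)$, and $m_\ell(\Phi)$ converges to $\nu_{K^{4/3}}(\Phi)$. Letting $K\to\infty$, we find $O\nu=\nu$.

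\subsection{The screening length}

Let $\kappa_z$ be the monomer covariance under $\mu_z$, which is translation invariant. Apply Lemma \ref{Lem:screen} to $z\ind_{\Lambda_{2\ell}}$, keep the terms with $u\in\Lambda_\ell$ and $|u-v|\leq p$, and divide by $|\Lambda_\ell|$. Letting $\ell\to\infty$ and then $p\to\infty$, we get
\begin{equation}\label{eq:moment}
\sum_v|v|\,|\kappa_z(0,v)|\leq C/\xi.
\end{equation}
By the same lemma, the average over $u\in\Lambda_\ell$ of $\sum_{|v-u|>p}|\kappa(u,v)|$ is at most $C/(\xi p)$, uniformly in $\ell$. So the sum rule of Lemma \ref{Lem:paths}(1) passes to the limit. In particular $\sum_v|\kappa_z(0,v)|=2\rho(1-\rho)$, which is of order $\xi^{-2}$.

Let $Q_B=\sum_{v\in B}q(v)n_v$ be the monomer charge of a square $B$ of side $r$. By the sum rule and the signs of the covariances,
\begin{equation}\label{eq:perimeter}
\Var(Q_B)=\sum_{u\in B,\,v\notin B}|\kappa_z(u,v)|\leq2r\sum_v|v|\,|\kappa_z(0,v)|.
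\end{equation}

The process $\nu$ is stationary, has positive intensity and has no coincident points. Hence for some $\epsilon>0$ a square of side $\epsilon$ contains exactly one point with positive probability. By charge conjugation, the total charge of this square is not deterministic. By convergence in law, $\Var(Q_B)\geq c$ for $r=\lfloor\epsilon/\delta\rfloor$ and small $z$. In view of \eqref{eq:perimeter}, the bound \eqref{eq:moment} is sharp up to a constant. The results of this section give:

\begin{Thm}\label{Thm:main}
Consider the monomer-dimer model on $\Z^2$ with monomer activity $z\searrow0$.
\begin{enumerate}
\item There is $\rho_*\in(0,\infty)$ such that $\rho(z)\sim\rho_*z^{8/7}$ and $f(z)-f(0)\sim\frac78\rho_*z^{8/7}$.
\item Under $\mu_z$, the marked point process $\{(z^{4/7}v,q(v)):v\text{ is a monomer}\}$ converges in law to a process $\nu$ of intensity $\rho_*$, which is invariant under Euclidean motions and charge conjugation. It is the limit as $K\to\infty$, in total variation on bounded windows, of the Coulomb gas \eqref{eq:gas} in $[-2K,2K]^2$ seen from a uniform point of $[-K,K]^2$.
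\item The mean range of the monomer covariance satisfies
$$cz^{-4/7}\leq\frac{\sum_v|v|\,|\Cov_{\mu_z}(n_0,n_v)|}{\sum_v|\Cov_{\mu_z}(n_0,n_v)|}\leq Cz^{-4/7}.$$
The monomer charge of any square of side $r$ has variance at most $Crz^{4/7}$.
\end{enumerate}
\end{Thm}

\section{Relations with other approaches}

\subsection{Ising models and the sine-Gordon field}

In the bosonization rules of \cite{Dub11}, the sum of the two unit magnetic insertions corresponds to the product $\sigma\sigma^\dagger$ of two critical Ising spins. A small monomer activity is thus analogous to a weak coupling between two critical Ising layers. The exponent $7/4$ is $2-2\cdot\frac18$, where $\frac18$ is the dimension of the spin.

Theorem \ref{Thm:main} is a counterpart of the results of Camia, Garban and Newman \cite{CGN} on the critical Ising model in a magnetic field. Those rest on ferromagnetic correlation inequalities, whose role is played here by Lemma \ref{Lem:screen}. Free field limits are now known for a range of interacting 6-vertex models (\cite{DKLM,ADHLM}). These are critical models with a height function, while monomers destroy the height function and generate a finite length scale.

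The gas \eqref{eq:gas} is the charge representation of the massless sine-Gordon field at $\beta^2=\pi$, in the normalization where the free fermion point is $\beta^2=4\pi$. Near-critical dimers have been related to the sine-Gordon field at the latter point (\cite{BMR}, see also \cite{BW}). Infinite-volume states of continuum Coulomb gases were constructed by Fr\"ohlich and Park \cite{FP}. By Fatou's lemma, the last bound in Theorem \ref{Thm:main} gives a perimeter law for the charge variance under $\nu$, of the kind discussed by Martin and Yalcin \cite{MY}.

Two predictions are not proved here. The first is the value of $\rho_*$. Zamolodchikov's nonrigorous formula for the sine-Gordon free energy \cite{Zam}, with the value $c_1\approx0.2474$ of \cite{FS,Hartwig}, suggests $\rho_*\approx0.51$. The second is exponential decay of covariances at a rate of order $z^{4/7}$, as in \cite{CJN} for the Ising model. We only control their first moment.

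\subsection{Superposition and reflection arguments}

The path representation of monomer covariances is due to Heilmann and Lieb \cite{HL}. It underlies the uniqueness proof of van den Berg \cite{vdB} and the bounds of Quitmann \cite{Qui} on the correlation length. Switching inequalities of the type \eqref{eq:switch} were used by Kenyon, Randall and Sinclair \cite{KRS}. A linear bound on the density, as in \eqref{eq:linear}, appears in the work of Csikv\'ari \cite{Csi} on vertex-transitive bipartite graphs.

The inequality \eqref{eq:chess} is a chessboard estimate in the sense of \cite{FILS}. Applied site by site to the external field, that estimate produces columnar edge weights and loses a factor $\log\xi$. This is why the field is treated through \eqref{eq:separate} and a determinant.

\subsection{Consequences for matchings}

Let $\pm i\lambda_j$ be the zeros of $Z_N$. The measures $N^{-2}\sum_j(\delta_{\lambda_j}+\delta_{-\lambda_j})$ converge to the {\em matching measure} $\eta$ of $\Z^2$ (\cite{ACH}), and $\rho(z)=\int z^2(z^2+\lambda^2)^{-1}d\eta(\lambda)$. Let $\eta_t$ be the image of $t^{-8/7}\eta$ under $\lambda\mapsto(\lambda/t)^2$. For $s>0$, as $t\searrow0$,
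$$\int\frac{d\eta_t(x)}{s+x}=\frac{\rho(t\sqrt s)}{s\,t^{8/7}}\longrightarrow\rho_*s^{-3/7}.$$
The limit is the Stieltjes transform of the measure on $[0,\infty)$ with distribution function $\frac7{4\pi}\sin(\frac{4\pi}7)\rho_*x^{4/7}$. By the continuity theorem for Stieltjes transforms, $\eta_t([0,1])$ converges to its value at $x=1$.

The exponential growth rate per site of the number of matchings with monomer density $p$ is the Legendre transform $h(p)=\inf_{z>0}(f(z)-p\log z)$ (see \cite{ACH,Csi}). The infimum is attained where $\rho(z)=p$, so that $z\sim(p/\rho_*)^{7/8}$ as $p\searrow0$. Consequently:

\begin{Cor}
As $t\searrow0$ and $p\searrow0$,
$$\eta([-t,t])\sim\frac{7\sin(4\pi/7)}{4\pi}\,\rho_*\,t^{8/7},\qquad h(p)=f(0)+\frac78\,p\log\frac{e\rho_*}p+o(p).$$
\end{Cor}

\end{document}
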